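# Random square-summable perturbations on the strip: arbitrary backgrounds and asymptotic completeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** González and Sadel proved that a constant Schrödinger operator on a strip, perturbed by an independent random $\ell^2$ matrix potential, has purely absolutely continuous spectrum away from band edges, apart from a discrete set of eigenvalues. We extend this to arbitrary bounded backgrounds, at energies where each channel either conducts or is uniformly closed. We also prove that the wave operators exist and are complete there almost surely. In width one, this gives an almost sure Kato–Rosenblum theorem for random $\ell^2$ potentials over every bounded background. The main new tool is a uniform $L^p$ bound, for every finite $p$, for transfer matrices on the absolutely continuous spectrum. Finally, we show that the deterministic analogue, conjectured by Kiselev, Last and Simon, is false.

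## 1. Introduction

On $\ell^2(\mathbb N_0;\mathbb C^l)$ let
$$(H_0\psi)_n=-\psi_{n+1}-\psi_{n-1}+B_n\psi_n,\qquad \psi_{-1}=0,$$
where $(B_n)$ is any bounded deterministic sequence of Hermitian matrices. Let $H=H_0+V$, where $(V\psi)_n=V_n\psi_n$ with random Hermitian $V_n$. Write $\mathcal F_n=\sigma(V_0,\dots,V_n)$ and $\mathbb E_n=\mathbb E(\,\cdot\,|\mathcal F_n)$. We assume that, for some deterministic $\tau_n$,
$$\|\mathbb E_{n-1}V_n\|+\mathbb E_{n-1}\|V_n\|^2\le\tau_n,\qquad \sum_n\tau_n<\infty .\tag{A}$$
For independent $V_n$ this is exactly the hypothesis of González and Sadel [GS]. It implies $V_n\to0$ almost surely.

### Known results

Suppose $B_n=A$ is constant and the $V_n$ are independent. Let $\Sigma$ be $\sigma(H_0)$ with all band edges removed. The main theorem of [GS] says that the spectrum in $\Sigma$ is almost surely purely absolutely continuous (a.c.), apart from eigenvalues that do not accumulate in $\Sigma$ and avoid the intersection of the open bands. It extends [KLS1, LS, FHS]. The recent paper [BST] gives multiplicity criteria and applies them to growing families of free wires and to the Bethe lattice.

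For general backgrounds and $l=1$, Kiselev, Last and Simon conjectured that every $\ell^2$ perturbation preserves the essential support of the a.c. spectrum ([KLS2]; see the introduction of [BL]). Free and periodic backgrounds are treated in [DK, K]. Breuer and Last [BL] proved the random version for the part of the a.c. spectrum with bounded eigenfunctions. By Avila [Av], eigenfunctions on the a.c. spectrum need not be bounded.

On the scattering side, Christ and Kiselev [CK] treat scalar continuum potentials in $L^p$ with $p<2$, and obtain asymptotic completeness for a random model. Denisov and Young [DY] treat scalar Szegő-class perturbations of the free Jacobi matrix under an additional logarithmic condition.

### New results

For real $E$, solutions of the eigenvalue equation of $H_0$ satisfy $x_{n+1}=T_nx_n$, where
$$x_n=\binom{\psi_n}{\psi_{n-1}},\qquad T_n=\begin{pmatrix}B_n-E&-1\\1&0\end{pmatrix}.$$
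Let $T_{n,m}$ be the matrix taking $x_m$ to $x_n$.

For $0\le h<l$, let $\mathcal O_h$ be the set of energies with *$h$ uniformly closed channels*. This means that there are constants $C$ and $1\le a<b$, and a projection $\Pi$ on $\mathbb C^{2l}$ with $\dim\ker\Pi=h$, such that $\Pi_n=T_{n,0}\Pi T_{0,n}$ satisfies
$$\|T_{n,m}\Pi_m\|\le Ca^{n-m},\qquad \|T_{m,n}(1-\Pi_n)\|\le Cb^{-(n-m)}\qquad(n\ge m\ge0).\tag{1}$$
For $h=0$ this is no condition, so $\mathcal O_0=\mathbb R$.

The set $\mathcal O_h$ is open, and the *slow space* $F=\operatorname{Ran}\Pi$ is determined by $E$ and $h$ (Section 2). Solutions with $x_0\in F$ are called slow. Let $\mathfrak m_{H_0}(E)$ be the multiplicity of the a.c. spectrum, and put
$$g_n(E)=1+\|T_{n,0}(E)|_F\|,\qquad \mathcal A_h=\{E\in\mathcal O_h:\mathfrak m_{H_0}(E)=l-h\},\qquad \mathcal A=\bigcup_{h<l}\mathcal A_h,$$
$$\mathcal S_h=\Big\{E\in\mathcal O_h:\ \sum_n\tau_ng_n^8<\infty,\quad \liminf_{L\to\infty}\frac1L\sum_{n\le L}g_n^2<\infty\Big\}.$$

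**Theorem 1.** Assume (A).

**(a)** The sets $\mathcal S_h$ and $\mathcal A_h$ agree up to a Lebesgue null set.

Moreover, the following hold almost surely.

**(b)** The spectrum of $H$ is purely a.c. on $\mathcal S_h\setminus\mathcal E_h$. Here $\mathcal E_h$ is a set of eigenvalues with exponentially decaying eigenfunctions, it has no accumulation point in $\mathcal O_h$, and $\mathcal E_0=\emptyset$.

**(c)** The strong limits
$$\Omega_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}1_{\mathcal A}(H_0)P_{\rm ac}(H_0)$$
exist, and their range is $\operatorname{Ran}1_{\mathcal A}(H)P_{\rm ac}(H)$.

**(d)** The sets $\{\mathfrak m_H=l\}$ and $\{\mathfrak m_{H_0}=l\}$ agree up to a null set.

**(e)** If the $V_n$ are independent and $V_0$ has a density on the Hermitian matrices, then every $\mathcal E_h$ is empty.

For constant $B$ and $E\in\Sigma$, take $\Pi$ to be the spectral projection of the transfer matrix for the closed unit disc. Then $g_n$ is bounded, so $E\in\mathcal S_h$, where $h$ is the number of hyperbolic channels. Thus **(b) contains the main theorem of [GS]**.

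For periodic $B$, Floquet theory gives the same conclusion for all $E\in\sigma_{\rm ess}(H_0)$ other than the finitely many critical values of the band functions. We obtain the following.

**Corollary.** Assume (A). In each of the following cases, the wave operators of $(H,H_0)$ almost surely exist on the whole a.c. subspace of $H_0$ and map it onto the a.c. subspace of $H$.

1. $l$ is arbitrary and $B$ is constant or periodic. Here also $\sigma_{\rm sc}(H)=\emptyset$, so asymptotic completeness holds.
2. $l=1$ and $B$ is any bounded sequence.

Case 1 strengthens the conclusion of [GS] under their own hypothesis. Case 2 removes the bounded-eigenfunction assumption of [BL] for potential perturbations, and adds scattering. The exponent $2$ in (A) is optimal, since random potentials of size $n^{-1/2}$ destroy the a.c. spectrum [KLS1].

The key estimate is deterministic.

**Theorem 2.** For every bounded $B$, every $h<l$ and every $p<\infty$, there is a measurable $w$, positive a.e. on $\mathcal A_h$, such that
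$$\sup_n\int_{\mathcal A_h}g_n(E)^p\,w(E)\,dE<\infty .$$

For $l=1$ and $p=2$ this is due to Last and Simon [LS]. For orthogonal polynomials on the circle, bounds with some $p>2$ are known under a Muckenhoupt condition on the measure [AAD]. Theorem 2 needs no regularity of the spectral measure.

**Theorem 3.** Let $l=1$. There are a sequence $B_n\to0$ and a deterministic $V\in\bigcap_{p>1}\ell^p$ with the following properties. The transfer matrices of $H_0$ are bounded for a.e. $E\in[-2,2]$, so $\mathfrak m_{H_0}=1$ a.e. there. But $H_0+V$ has no a.c. spectrum.

So the Kiselev–Last–Simon conjecture is false, whereas its random version is true. To my knowledge all three theorems are new. For $l\ge2$ there may be a.c. spectrum outside $\mathcal A$, and I make no claim about its stability.

Besides standard spectral theory, we use the Burkholder–Rosenthal inequality [P]: for Hilbert-space-valued martingale differences $d_n$ and $p\ge2$,
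$$\mathbb E\Big\|\sum d_n\Big\|^p\le C_p\,\mathbb E\Big(\sum\mathbb E_{n-1}\|d_n\|^2\Big)^{p/2}+C_p\sum\mathbb E\|d_n\|^p.\tag{BR}$$

## 2. Preliminaries

### Dichotomies

By (1), $\|(1-\Pi)x\|\le Cb^{-n}\|T_{n,0}x\|$. Hence $F$ consists exactly of the initial data of solutions that are $o(b^n)$. In particular, polynomially bounded solutions are slow. Two slow spaces with the same $h$ are nested and of equal dimension, so they coincide.

Let $\mathcal J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $X^\dagger=\mathcal J^{-1}X^*\mathcal J$. Then $T_{n,m}^\dagger=T_{m,n}$, and (1) gives
$$\|T_{n,m}(1-\Pi_m^\dagger)\|\le Cb^{-(n-m)}\qquad(n\ge m).\tag{2}$$
Thus solutions with data in the $h$-dimensional space
$$F^\#=\ker\Pi^\dagger=\{y:x^*\mathcal Jy=0\text{ for all }x\in F\}$$
decay like $b^{-n}$. The identity $T_{n,m}\Pi_m=\Pi_nT_{n,m}(1-\Pi_m^\dagger)+(T_{n,0}\Pi)(T_{m,0}\Pi)^\dagger$ now yields
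$$\|T_{n,m}\Pi_m\|\le Cg_ng_m\qquad(n\ge m).\tag{3}$$
Any projection $P$ with kernel $F$ satisfies $P=(1-\Pi)+\Pi P(1-\Pi)$. Therefore
$$\sup_n\big(\|PT_{0,n}\|+\|T_{n,0}PT_{0,n}\|\big)<\infty.\tag{4}$$

Define $\mathcal G_{n,m}=T_{n,m}\Pi_m$ for $n\ge m$ and $\mathcal G_{n,m}=-T_{n,m}(1-\Pi_m)$ for $n<m$. Put $X_n=\mathcal G_{n,0}$. The next lemma is the classical roughness of dichotomies [Co].

**Lemma 4.** Let $E_0\in\mathcal O_h$. There are a compact interval $I$ centred at $E_0$ and $\delta\in(0,1]$ such that $H_0+W$ satisfies (1) whenever $E\in I$ and $\sup\|W_n\|\le\delta$. The constants and $\ker\Pi$ can be taken independent of $(E,W)$. For two such pairs, distinguished by primes,
$$X_n'-X_n''=\sum_{k\ge0}\mathcal G''_{n,k+1}(T_k'-T_k'')X_k'.\tag{5}$$

*Proof.* Start with (1) at $E_0$ and fix $a<a_1<b_1<b$. For $c\in\{a_1,b_1\}$, consider sequences with norm $\sup c^{-n}\|x_n\|$. In this space the problem
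$$x_{n+1}-T_nx_n=y_{n+1}\quad(n\ge0),\qquad \Pi x_0=\Pi y_0$$
has the unique solution $x=\mathcal Gy$, and $\mathcal G$ is bounded. By a Neumann series, unique solvability persists under uniformly small changes of the $T_n$. The new kernel satisfies $\|\mathcal G'_{n,m}\|\le C\min(a_1^{n-m},b_1^{n-m})$.

By uniqueness, $\mathcal G'_{m,m}$ is the projection onto the data at $m$ of $O(a_1^n)$ solutions, along $T'_{m,0}\ker\Pi$. This gives (1) with rates $a_1,b_1$. Formula (5) is the resolvent identity for this problem. ∎

By (5), each $X_n$ is Lipschitz in $E\in I$. Hence so is $F$, and $g_n$ is continuous.

### Weyl solutions

The facts in this subsection apply to any bounded potential, hence also to $H$.

Let $\delta_n:\mathbb C^l\to\ell^2$ be the embedding at site $n$. Put $G_{nm}(z)=\delta_n^*(H_0-z)^{-1}\delta_m$ and $M=G_{00}$. The range of $\delta_0$ is cyclic, so $\mathfrak m_{H_0}(E)=\operatorname{rank}\operatorname{Im}M(E+i0)$ for a.e. $E$.

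At real $E$ write $M=M(E+i0)$. Let $D_n,\Psi_n^+,\Psi_n^-$ be the matrix solutions whose data $(\psi_0,\psi_{-1})$ are $(1,0)$, $(M,1)$, $(M^*,1)$. Then $\Psi_n^\pm=G_{n0}(E\pm i0)$. Since $G_{mn}=D_mG_{0n}$ for $m\le n$,
$$\Psi_n^+-\Psi_n^-=2iD_n\operatorname{Im}M,\qquad G_{nn}(E+i0)=\Psi_n^+D_n^*=D_n\Psi_n^{-*}.\tag{6}$$

We also use a Shnol-type cutoff. Let $\phi$ be any solution at $E$, and put $\chi_n=(1-n/L)_+$ and $\|\phi\|_L^2=\sum_{n=0}^L\|\phi_n\|^2$. Commuting $H_0$ with $\chi$ gives
$$\|(H_0-z)\chi\phi-\delta_0\phi_{-1}\|\le 3L^{-1}\|\phi\|_L\qquad(|z-E|\le1/L).\tag{7}$$

**Lemma 5.** For a.e. $E\in\mathcal O_h$:

(i) $F\supset\{(u,v):u-Mv\in\operatorname{Ran}\operatorname{Im}M\}$, and hence $\mathfrak m_{H_0}(E)\le l-h$.

(ii) If $\liminf L^{-1}\sum_{n\le L}g_n^2<\infty$, then $\mathfrak m_{H_0}(E)=l-h$.

*Proof.* (i) The entries of $G_{n0}$ are Cauchy transforms of measures of total variation at most one. The weak $L^1$ bound and Borel–Cantelli give $\Psi_n^\pm=O(n^2)$ for a.e. $E$. So their columns are slow. Their data span the stated space, which has dimension $l+\mathfrak m_{H_0}(E)$.

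(ii) The vectors $u$ with $(u,0)\in F$ form a space of dimension at least $l-h$. Take such a $u\ne0$, let $\phi$ be its solution, and put $z=E+i/L$. By (7),
$$\|u\|^2=\langle(H_0-\bar z)\chi\phi,(H_0-z)^{-1}\delta_0u\rangle\le 3L^{-1/2}\|\phi\|_L\,\langle u,\operatorname{Im}M(z)u\rangle^{1/2}.$$
Letting $L\to\infty$ along a suitable sequence gives $\langle u,\operatorname{Im}M\,u\rangle>0$. ∎

## 3. Proof of Theorem 2 and Theorem 1(a)

We choose a dissipative boundary condition that makes all diagonal Green functions nearly imaginary on a given set of energies. This is suggested by the reflectionless property of a.c. spectrum, due to Breimesser–Pearson and Remling (see [R]). The following lemma turns that information into $L^p$ bounds.

**Lemma 6.** Let $p\ge1$ and let $A\subset\mathbb R$ be Borel. There is a function $w$, positive a.e. on $A$, such that
$$\int_A|f(E+i0)|^pw(E)\,dE\le|f(i)|^p$$
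for every analytic $f:\mathbb C_+\to\mathbb C_+$ with $|\operatorname{Re}f|\le\frac1{2p}\operatorname{Im}f$ a.e. on $A$.

*Proof.* Let $\omega(z)$ be the harmonic measure of $\mathbb R\setminus A$, and put $\kappa=1/(\pi p)$. The bounded harmonic function $\arg(f/i)$ has modulus at most $\frac1{2p}+\frac\pi2\omega$. Since $\cos1>\frac12$,
$$|f|^p\le2\operatorname{Re}\,(f/i)^p\qquad\text{on }\{\omega\le\kappa\}.$$

Let $\beta_t$ be Brownian motion from $z\in\mathbb C_+$, with exit time $\sigma$. Let $\mathcal N$ be the event that $\omega(\beta_t)<\kappa$ for all $t<\sigma$. Doob's inequality gives $\Pr(\mathcal N^c)\le\omega(z)/\kappa$. Define $\nu_z(Q)=\Pr(\mathcal N,\beta_\sigma\in Q)$. This measure is absolutely continuous and does not depend on $f$.

If $\omega(z)\ge\kappa$, then $\nu_z=0$. Otherwise $\operatorname{Re}(f/i)^p(\beta_t)$, stopped when $\omega(\beta_t)$ reaches $\kappa$, is a nonnegative local martingale on $[0,\sigma)$. Also $f(\beta_t)\to f(\beta_\sigma+i0)$ almost surely, because $(f-i)/(f+i)$ is the Poisson integral of its boundary values. Fatou's lemma and the Schwarz–Pick lemma give
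$$\int|f|^p\,d\nu_z\le2|f(z)|^p\le C_z|f(i)|^p.$$

Choose $(z_k)_{k\ge1}$ dense in $\mathbb C_+$ and put $w\,dE=\sum_k2^{-k}C_{z_k}^{-1}\nu_{z_k}$. Let $Q=A\cap\{w=0\}$. The harmonic measure of $Q$ is at most $\omega/\kappa$ at every $z_k$, hence everywhere. At almost every point of $Q$ these two functions have boundary values $1$ and $0$. So $|Q|=0$. ∎

*Proof of Theorem 2.* We may assume $p\ge2$. Put $\varepsilon=1/(2p)$. Fix $E\in\mathcal A_h$ outside the null sets of Section 2. Constants may depend on $E$, but not on $n$.

Let $q$ be the orthogonal projection onto $\ker\operatorname{Im}M$. Let $Z$ be the inverse of $\operatorname{Im}M$ on its range, extended by zero. By Lemma 5(i) and a dimension count, $F$ is the kernel of the projection
$$P(u,v)=(q(u-Mv),0).$$
Constancy of the Wronskian gives $\psi_0-M\psi_{-1}=\Psi_{n-1}^{-*}\psi_n-\Psi_n^{-*}\psi_{n-1}$ for every solution $\psi$. So the upper right blocks of $PT_{0,n}$ and $T_{n,0}PT_{0,n}$ are $-q\Psi_n^{-*}$ and $-D_nq\Psi_n^{-*}$. By (4), the sequences
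$$\Psi_n^+q=\Psi_n^-q,\qquad D_nq\Psi_n^{-*}=(\Psi_n^+qD_n^*)^*$$
are bounded.

Substitute $D_n(1-q)=(\Psi_n^+-\Psi_n^-)Z/(2i)$ in both formulas for $G_{nn}$ in (6). This gives
$$\Gamma_n:=G_{nn}+\tfrac i2\Psi_n^+Z\Psi_n^{-*}=\Psi_n^+qD_n^*+\tfrac i2\Psi_n^+Z\Psi_n^{+*}=D_nq\Psi_n^{-*}+\tfrac i2\Psi_n^-Z\Psi_n^{-*}.$$
Put $s_n=\|\Psi_n^+\|^2+\|\Psi_n^-\|^2$. It follows that, for some $c>0$,
$$|\operatorname{Re}\operatorname{tr}\Gamma_n|\le C,\qquad \operatorname{Im}\operatorname{tr}\Gamma_n\ge2cs_n-C.\tag{8}$$
Since the columns of $\Psi^\pm$ span the slow solutions, also $g_n^2\le C(1+s_n+s_{n-1})$.

For a matrix $\Lambda$ with $\operatorname{Im}\Lambda>0$, the function
$$G^\Lambda_{nn}(z)=G_{nn}(z)-G_{n0}(z)(M(z)+\Lambda)^{-1}G_{0n}(z)$$
is a diagonal block of $(H_0+\delta_0\Lambda^{-1}\delta_0^*-z)^{-1}$. On $\mathbb C_+$ it is analytic, has nonnegative imaginary part, and has norm at most $1/\operatorname{Im}z$.

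At our energy, $\Lambda=-M^*+itq$ with $t>0$ has positive definite imaginary part, and
$$-(M+\Lambda)^{-1}=\tfrac i2Z+\tfrac itq.$$
Take $t$ large and then perturb $\Lambda$ slightly. We obtain $\Lambda$ with entries in $\mathbb Q+i\mathbb Q$ such that
$$|\operatorname{tr}(G^\Lambda_{nn}(E+i0)-\Gamma_n)|\le\varepsilon cs_n\qquad\text{for all }n.$$
By (8), for a large integer $j$ the functions $f_n=\operatorname{tr}G_{nn}^\Lambda+ij$ satisfy, at $E+i0$,
$$|\operatorname{Re}f_n|\le\varepsilon\operatorname{Im}f_n,\qquad g_{n+1}^2\le j(|f_n|+|f_{n+1}|)\qquad\text{for all }n\ge0.\tag{9}$$

There are countably many pairs $(\Lambda,j)$, and the Borel sets on which (9) holds cover almost all of $\mathcal A_h$. On each of these sets Lemma 6 gives the required bound, because $|f_n(i)|\le l+j$. Add the resulting weights with sufficiently small positive coefficients. ∎

*Proof of Theorem 1(a).* Theorem 2 with $p=8$, Tonelli's theorem and Fatou's lemma show that almost every point of $\mathcal A_h$ lies in $\mathcal S_h$. Lemma 5(ii) gives the converse. ∎

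## 4. Moments of slow solutions

The interiors of countably many intervals from Lemma 4 cover $\mathcal O_h$. Fix one such interval $I$, its $\delta$, and $\theta=a/b<1$.

The truncated potential $V_n1_{\{\|V_n\|\le\delta\}}$ satisfies (A), for the same filtration, with $(1+\delta^{-1})\tau_n$. Almost surely it differs from $V$ at only finitely many sites. In this section $V$ denotes the truncated potential.

Let $V^N_n=V_n1_{\{n<N\}}$ for $0\le N\le\infty$. A superscript $N$ refers to $H_N=H_0+V^N$. Put $Y_n=X_n^n$. This matrix is $\mathcal F_{n-1}$-measurable, and it plays the role of the Schur complement in [GS].

For $k\ge n$ we have $\|X_k^n\|\le Ca^{k-n}\|Y_n\|$. So (5) gives
$$\|X_n^N-Y_n\|\le C\|Y_n\|\sum_{n\le k<N}\theta^{k-n}\|V_k\|\qquad(n\le N\le\infty).\tag{10}$$
In particular $\|X_n^\infty\|\le C\|Y_n\|$.

**Lemma 7.** For $p\ge2$ and $E\in I$,
$$\mathbb E\|Y_n\|^p\le C_p\,g_n^p\exp\Big(C_p\sum_k\tau_kg_k^{2p}\Big).$$

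*Proof.* By (5), $Y_n=X_n^0+g_n\sum_{k<n}e_k$, where
$$e_k=g_n^{-1}\,\mathcal G^k_{n,k+1}\begin{pmatrix}V_k&0\\0&0\end{pmatrix}X_k^{k+1}.$$
The potential $V^k$ vanishes from site $k$ on. Hence $\Pi^k_{k+1}$ and $\Pi_{k+1}$ have the same range, and
$$\mathcal G^k_{n,k+1}=T_{n,k+1}\Pi_{k+1}\Pi^k_{k+1}.$$
This matrix is $\mathcal F_{k-1}$-measurable. By (3) and $g_{k+1}\le Cg_k$, its norm is at most $Cg_ng_k$.

By (10), $\|X_k^{k+1}-Y_k\|\le C\|V_k\|\|Y_k\|$. With $y_k=\|Y_k\|/g_k$ we obtain
$$\|e_k\|\le Cg_k^2\|V_k\|y_k,\qquad \|\mathbb E_{k-1}e_k\|\le Cg_k^2\tau_ky_k.$$
Apply (BR) to $e_k-\mathbb E_{k-1}e_k$, and then Jensen's inequality for the finite measure $(\tau_k)$. The result is
$$\mathbb Ey_n^p\le C_p+C_p\sum_{k<n}\tau_kg_k^{2p}\,\mathbb Ey_k^p.$$
The discrete Gronwall inequality finishes the proof. ∎

## 5. Proof of Theorem 1(b) and (e)

We return to the original $V$, keeping $Y_n$ for its truncation. The two potentials differ at finitely many sites. So almost surely $H$ satisfies (1) throughout $I$, with a random constant uniform in $E$. Its slow space $F_H(E)$ is Lipschitz in $E$, and its slow solutions satisfy
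$$\|x_n\|\le C(1+\|Y_n(E)\|)\|x_0\|,\tag{11}$$
again with a random $C$.

**The exceptional set.** Let $\mathcal E_h$ consist of those $E\in\mathcal O_h$ for which $F_H(E)^\#$ contains a nonzero vector $(u,0)$. It is empty for $h=0$.

By (2), each $E\in\mathcal E_h\cap I$ has a normalized eigenfunction with $\|\psi_n\|\le Cb^{-n}$. These bounds define a compact subset of $\ell^2$, which contains no infinite orthonormal family. Thus $\mathcal E_h\cap I$ is finite.

**A bound on the spectral measure.** Let $\mu(\cdot)=\operatorname{tr}\delta_0^*1_{(\cdot)}(H)\delta_0$. By the definition of $F^\#$, the map $F_H(E)\ni(u,v)\mapsto v$ is onto $\mathbb C^l$ when $E\notin\mathcal E_h$. On a compact subset of $I\setminus\mathcal E_h$ it has uniformly bounded right inverses.

Apply (7) to slow solutions with prescribed $\phi_{-1}$, and use (11). For $E$ in such a compact set and $J=[E-1/L,E+1/L]$, this gives
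$$\mu(J)\le C|J|\,\Theta(E,L),\qquad \Theta(E,L)=\frac1L\sum_{n\le L}(1+\|Y_n(E)\|)^2.\tag{12}$$

**Absolute continuity.** The set $\mathcal S_h\cap I$ is the union over $k\in\mathbb N$ of the Borel sets $S^k$ on which both quantities defining $\mathcal S_h$ are less than $k$. Fix $k$.

For each $j$ and each $E\in S^k$, choose $L\ge j$ with $\sum_{n\le L}g_n^2\le kL$. The Besicovitch covering theorem selects a deterministic cover of $S^k$ by such intervals $J_i=[E_i-1/L_i,E_i+1/L_i]$, with overlap bounded by an absolute constant. Put
$$\Xi_j=\sum_i|J_i|\,\Theta(E_i,L_i)^2.$$
Lemma 7 with $p=4$ and Minkowski's inequality give $\sup_j\mathbb E\,\Xi_j<\infty$. So $\liminf_j\Xi_j<\infty$ almost surely.

On this event let $N\subset S^k\setminus\mathcal E_h$ be any compact null set. For large $j$, the centres of the intervals meeting $N$ lie in a fixed compact subset of $I\setminus\mathcal E_h$. By (12) and Cauchy–Schwarz,
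$$\mu(N)\le C\,\Xi_j^{1/2}\,\big|N+[-2/j,2/j]\big|^{1/2}.$$
Hence $\mu(N)=0$. Inner regularity proves (b).

**Proof of (e).** Let $h\ge1$ and condition on $(V_n)_{n\ge1}$. The space $F_H(E)^\#$, transported to site 1, does not depend on $V_0$. It has dimension $h$ and is locally Lipschitz in $E$.

If $E\in\mathcal E_h$, this space contains a pair $(\psi_1,\psi_0)$ with $\psi_0\ne0$ and
$$V_0\psi_0=\psi_1+(E-B_0)\psi_0.$$
The energy and the complex line through this pair depend on $2h-1$ real parameters. Given them, the equation determines $V_0$ up to a Hermitian matrix on $\psi_0^\perp$, in a locally Lipschitz way. So the set of such $V_0$ has Hausdorff dimension at most $2h-1+(l-1)^2<l^2$, and it has probability zero. ∎

## 6. Proof of Theorem 1(c)

We need a maximal inequality in time that uses only conditional second moments. The proof adapts Ossiander's chaining with truncation [O].

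**Lemma 8.** Let $d_n(t)$, $t\in[0,\infty]$, be finitely many continuous processes with values in a separable Hilbert space. Suppose that $d_n$ and $\zeta_n$ are $\mathcal F_n$-measurable, that $d_n(0)=0$ and $\mathbb E_{n-1}d_n(t)=0$, and that
$$\|d_n(t)-d_n(s)\|\le\zeta_n\,\alpha_n([s,t])^{3/8},\qquad \|\mathbb E_{n-1}\zeta_n^2\|_{L^2(\mathbb P)}\le c_n.$$
Here the $\alpha_n$ are deterministic atomless measures of mass at most one. Then
$$\mathbb E\sup_t\Big\|\sum_nd_n(t)\Big\|\le C\Big(\sum_nc_n\Big)^{1/2}.$$

*Proof.* By scaling, assume $\sum c_n=1$. Repeated bisection gives nested partitions $\mathcal P_j$ of $[0,\infty)$ into $2^j$ intervals, each of $\sum c_n\alpha_n$-measure at most $2^{-j}$. For $Q\in\mathcal P_j$ put
$$\Delta_n(Q)=\zeta_n\alpha_n(Q)^{3/8},\qquad v(Q)=\sum_n\mathbb E_{n-1}\Delta_n(Q)^2,\qquad \lambda_j=2^{-j/6}.$$
Minkowski's and Jensen's inequalities give $\|v(Q)\|_{L^2}\le2^{-3j/4}$.

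If $(e_n)$ is adapted and $\|e_n\|\le\min(\Delta_n(Q),2\lambda_j)$, then (BR) gives
$$\mathbb E\Big\|\sum_n(e_n-\mathbb E_{n-1}e_n)\Big\|^4\le C\big(2^{-3j/2}+\lambda_j^22^{-3j/4}\big)\le C2^{-13j/12}.\tag{13}$$
So the maximum norm of $2^{j+1}$ such sums has expectation at most $C2^{-j/48}$.

It suffices to consider rational $t$. Let $Q_j\in\mathcal P_j$ contain $t$, and let $t_j$ be its left endpoint. Let $j_n\le\infty$ be the first $j$ with $\Delta_n(Q_j)>\lambda_j$. Then
$$d_n(t)=\sum_j1_{\{j<j_n\}}\big(d_n(t_{j+1})-d_n(t_j)\big)+\sum_j1_{\{j=j_n\}}\big(d_n(t)-d_n(t_j)\big).$$
Subtract $\mathbb E_{n-1}$ from every term, which leaves the left side unchanged. Then sum over $n$ for fixed $j$.

The terms of the first kind depend on $t$ only through $Q_{j+1}$, and (13) applies to them.

Before centring, a term of the second kind has norm at most $e_n=\Delta_n(Q_j)1_{\{j=j_n\}}$. This bound depends on $t$ only through $Q_j$, and $e_n\le\Delta_n(Q_j)^2/\lambda_j$. So these terms contribute at most
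$$\sum_n(e_n+\mathbb E_{n-1}e_n)\le\sum_n(e_n-\mathbb E_{n-1}e_n)+2v(Q_j)/\lambda_j.$$
For $j=0$ the expectation is at most 2. For $j\ge1$ we have $e_n\le\lambda_{j-1}\le2\lambda_j$, so (13) applies again. Finally,
$$\mathbb E\max_{Q\in\mathcal P_j}v(Q)/\lambda_j\le2^{j/2-3j/4+j/6}=2^{-j/12}.$$
All these bounds are summable in $j$. ∎

### Step 1: reductions

Fix $I$ as in Section 4. Finite rank perturbations have complete wave operators, by the Kato–Rosenblum theorem. By the chain rule, it therefore suffices to prove existence for the truncated potential, again called $V$.

Let $\boldsymbol\mu_N$ be the matrix spectral measure of $H_N$ at site 0, and let $\varrho_N$ be its a.c. density. By Theorem 2, almost all of $I\cap\mathcal A_h$ is covered by countably many compact subsets $K$ such that $\varrho_0$ and $\sum\tau_ng_n^{20}$ are bounded on $K$, and $\sup_n\int_Kg_n^{10}<\infty$. Fix such a $K$. By Lemma 7,
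$$r_n:=\|Y_n\|_{L^{10}(K)}\quad\text{satisfies}\quad\sup_n\mathbb Er_n^{10}<\infty.\tag{14}$$

The eigenfunction expansion [DPS] says that $\psi\mapsto\sum_nD_n^{N*}\psi_n$ is unitary onto $L^2(d\boldsymbol\mu_N)$ and turns $H_N$ into multiplication by $E$. Thus
$$U_N\psi=1_K\,\varrho_N^{1/2}\sum_nD_n^{N*}\psi_n$$
defines a partial isometry into $L^2(K;\mathbb C^l)$, with $U_N^*U_N=1_K(H_N)P_{\rm ac}(H_N)$. By Lemma 5(i), the columns of $D_n^N\varrho_N^{1/2}$ are slow. We may therefore replace $D_n^N$ in this formula by the upper left block $\xi_n^N$ of $X_n^N$.

By density and separability, it suffices to treat a single $f\in\operatorname{Ran}U_0^*$ with $U_0f$ bounded. We take $t\to+\infty$; negative times are treated in the same way.

### Step 2: Duhamel's formula

Put $f_t=e^{-itH_0}f$. Then
$$f_t(n)=\int_Ke^{-itE}\varphi_n(E)\,dE,\qquad \varphi_n=D_n^0\varrho_0^{1/2}U_0f,\qquad \|\varphi_n\|\le Cg_n1_K.$$
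After rescaling $f$, Plancherel's theorem shows that each measure $\alpha_n(dt)=\|f_t(n)\|^2dt$ has mass at most one. Define
$$k_n(t)(E)=i\int_0^te^{isE}f_s(n)\,ds.$$

The function $k_n(t)-k_n(s)$ is $2\pi i$ times the Fourier projection of $\varphi_n$ onto an interval. Its $L^2$ norm is $(2\pi\alpha_n([s,t]))^{1/2}$. Its $L^{10}$ norm is uniformly bounded, by M. Riesz's theorem. Interpolation gives
$$\|k_n(t)-k_n(s)\|_{L^{5/2}}\le C\alpha_n([s,t])^{3/8}.\tag{15}$$
In particular $k_n$ extends continuously to $t=\infty$.

Duhamel's formula reads
$$U_Ne^{itH_N}f_t=U_Nf+\varrho_N^{1/2}R_t^N,\qquad R_t^N=\sum_{n<N}\xi_n^{N*}V_nk_n(t).\tag{16}$$
For $N=\infty$ and finite $t$, the series converges in $L^2(K)$ after multiplication by $\varrho_\infty^{1/2}$.

### Step 3: convergence of the series

Put $d_n(t)=\xi_n^{n*}(V_n-\mathbb E_{n-1}V_n)k_n(t)\in L^2(K)$. Since $\frac1{10}+\frac25=\frac12$, the bounds (14) and (15) show that Lemma 8 applies, with $\zeta_n=Cr_n\|V_n-\mathbb E_{n-1}V_n\|$ and $c_n=C\tau_n$.

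The partial sums of $\sum d_n$ are therefore Cauchy in $L^1\big(\mathbb P;C([0,\infty];L^2(K))\big)$. Along some deterministic sequence $N_j$, they converge almost surely, uniformly in $t$.

By (10), for $n<N\le\infty$,
$$\sup_t\|\xi_n^{N*}V_nk_n(t)-d_n(t)\|_{L^2(K)}\le Cr_n\Big(\tau_n+\|V_n\|\sum_{k\ge n}\theta^{k-n}\|V_k\|\Big).$$
Here $r_n$ is $\mathcal F_{n-1}$-measurable, and $\mathbb E_{n-1}\|V_n\|\|V_k\|\le\tau_n+\tau_k$. So the right side is almost surely summable in $n$. Also, by (5), $\xi_n^N\to\xi_n^\infty$ uniformly on $K$ for each $n$.

Consequently, almost surely, the series $R_t^\infty$ converges along $N_j$, and
$$\lim_{t\to\infty}R_t^\infty=R_\infty^\infty=\lim_{j\to\infty}R_\infty^{N_j}\qquad\text{in }L^2(K).$$
Fix such a realization and put $u_t=e^{itH_\infty}f_t$. By (16), $U_\infty u_t$ converges in measure to
$$y=U_\infty f+\varrho_\infty^{1/2}R_\infty^\infty.$$
Fatou's lemma gives $\|y\|\le\|f\|$.

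### Step 4: no mass is lost

Choose a finitely supported $f'$ with $\|f-f'\|<\varepsilon$, and put $\Phi_N=\sum_n\xi_n^{N*}f'_n+R_\infty^N$.

For finite $N$ the wave operator exists by Kato–Rosenblum, and it is an intertwining isometry on the a.c. subspace. Letting $t\to\infty$ in (16) therefore gives, for every Borel set $K'\subset K$,
$$\|\varrho_N^{1/2}\Phi_N\|_{L^2(K')}\ge\|1_{K'}(H_0)f\|-\varepsilon.\tag{17}$$

By the theorems of Egorov and Lusin, there is a compact $K'\subset K$, with $|K\setminus K'|$ arbitrarily small, such that:

- $\Phi_N\to\Phi_\infty$ uniformly on $K'$ along a subsequence of $(N_j)$;
- $\Phi_\infty$ is continuous on $K'$;
- the singular part of $\boldsymbol\mu_\infty$ vanishes on $K'$.

Since $\int\operatorname{tr}\varrho_N\le l$, we can replace $\Phi_N$ by $\Phi_\infty$ in (17), with an error $o(1)$ along that subsequence.

Extend $\Phi_\infty|_{K'}$ to a bounded continuous function $\Phi$ on $\mathbb R$. The positive measures $\Phi^*d\boldsymbol\mu_N\Phi$ converge weakly to $\Phi^*d\boldsymbol\mu_\infty\Phi$. Under weak convergence, the mass of a closed set is upper semicontinuous. Hence (17) also holds for $N=\infty$ and this $K'$.

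Letting $K'$ exhaust $K$ gives $\|y\|\ge\|f\|-2\varepsilon$. Thus $\|y\|=\|f\|$.

Now $U_\infty u_t\to y$ in measure and $\|U_\infty u_t\|\le\|u_t\|=\|y\|$. So the convergence holds in $L^2$. Since $U_\infty$ is a partial isometry, $u_t\to U_\infty^*y$. This proves that $\Omega_\pm$ exist.

### Step 5: completeness

The operators $\Omega_\pm$ embed the a.c. part of $H_0$ over $\mathcal A_h$ isometrically into that of $H$, and they intertwine the two. The first has multiplicity $l-h$. The second has multiplicity at most $l-h$, by Lemma 5(i) applied to $H$. Multiplicities add under orthogonal sums, so the embedding is onto. ∎

## 7. Proof of Theorem 1(d)

One inclusion follows from (c). For the other, fix $E$ and let $T^V_{n,m}$ be the transfer matrices of $H$. Put $C_n=T^V_{0,n}T_{n,0}$ and $\gamma_n=\|T^V_{n,0}\|^2\ge1$. Then
$$C_{n+1}=\left[1+T^V_{0,n}\begin{pmatrix}0&0\\V_n&0\end{pmatrix}T^V_{n,0}\right]C_n.$$
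Everything on the right except $V_n$ is $\mathcal F_{n-1}$-measurable. By (A),
$$\|C_n\|_{\rm HS}^2\prod_{k<n}(1+2\tau_k\gamma_k^2)^{-1}$$
is a nonnegative supermartingale. It is therefore almost surely bounded.

Let $\mathcal B_E$ be the event that $\sum\tau_n\gamma_n^2<\infty$ and $\liminf L^{-1}\sum_{n\le L}\gamma_n<\infty$. Almost surely on $\mathcal B_E$, the sequence $C_n$ is bounded. Since $T_{n,0}=T^V_{n,0}C_n$, the condition $\mathbb P(\mathcal B_E)>0$ implies
$$\liminf_{L\to\infty} L^{-1}\sum_{n\le L}\|T_{n,0}\|^2<\infty.$$
By Lemma 5(ii) with $h=0$, it follows that $\mathbb P(\mathcal B_E)=0$ for a.e. $E$ with $\mathfrak m_{H_0}(E)<l$.

On the other hand, Theorem 2 applies to almost every realization of $H$. It shows that $\mathcal B_E$ occurs for a.e. $E$ with $\mathfrak m_H(E)=l$. Fubini's theorem completes the proof. ∎

## 8. Proof of Theorem 3

We sweep the gaps of long periodic blocks across the spectrum. This mechanism goes back to Last [L]. Here the blocks are sparse combs, which makes the required shifts very small.

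A *cell* is a stretch of $q$ sites with potential $\epsilon$ at the first site and $0$ elsewhere. Let $E=-2\cos\vartheta$ with $0<\vartheta<\pi$. The transfer matrix $P$ across a cell satisfies
$$\operatorname{tr}P=2\cos q\vartheta+\epsilon\,\frac{\sin q\vartheta}{\sin\vartheta}.\tag{18}$$

Put $\epsilon_j=4^{-j}$. We build the half-line from consecutive stages $j=1,2,\dots$. Stage $j$ has blocks $i=0,\dots,k_j$, and each block consists of $N_j$ cells with parameters $(q_j,\epsilon_j)$. This defines $B$. On block $(j,i)$, let $V$ be the constant
$$v_{j,i}=\frac{4\pi i}{k_jq_j}.$$

**The background.** Use a real basis in which the free transfer matrix is a rotation by $\vartheta$. Then $P\in SL_2(\mathbb R)$ differs from a rotation by $q\vartheta$ by $O_\vartheta(\epsilon)$, uniformly in $q$.

Suppose $|\sin q\vartheta|\ge\sqrt\epsilon$ and $\epsilon$ is small, depending on $\vartheta$. Then the eigenvalues of $P$ are nonreal, hence unimodular. Its eigenprojections are within $O_\vartheta(\sqrt\epsilon)$ of those of the rotation. Therefore
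$$\sup_{m\ge0}\|P^m\|\le1+C_\vartheta\sqrt\epsilon.$$

The set $\{\vartheta:|\sin q_j\vartheta|<2^{-j}\}$ has measure at most $\pi2^{-j}$. By Borel–Cantelli, for a.e. $\vartheta$ the bound above applies at all but finitely many stages. Since $\sum\sqrt{\epsilon_j}<\infty$, the transfer matrices of $H_0$ are bounded for a.e. $E\in[-2,2]$. Lemma 5 gives $\mathfrak m_{H_0}=1$ a.e. there. This holds for every choice of $k_j,N_j,q_j$.

**The parameters.** Let $I_j=[-2+1/j,\,2-1/j]$. On $I_{2j}$ we have $\frac12\le d\vartheta/dE\le C_j$. Choose, in this order:

1. $k_j$ with $4\pi C_j/k_j\le\epsilon_j/4$;
2. $N_j$ with $(1+\epsilon_j^2/20)^{N_j}\ge j(k_j+1)$;
3. $q_j\ge8\pi j$ with $(k_j+1)N_jq_j\,(4\pi/q_j)^{1+1/j}\le2^{-j}$.

The third condition gives $V\in\ell^p$ for every $p>1$.

**The perturbed operator.** For $E\in I_j$ write $E-v_{j,i}=-2\cos\vartheta_i$; these energies lie in $I_{2j}$. As $i$ runs from $0$ to $k_j$, the angle $q_j\vartheta_i$ moves monotonically through at least $2\pi$, in steps of at most $\epsilon_j/4$. So for some $i$ it is congruent modulo $2\pi$ to a number $x\in[\epsilon_j/4,\epsilon_j/2]$.

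By (18), the cells of that block satisfy
$$\operatorname{tr}P\ge2-x^2+0.9\,\epsilon_jx\ge2+\epsilon_j^2/10.$$
The spectral radius of $P$ is then at least $1+\epsilon_j^2/20$. Writing $T^{(j,i)}$ for the transfer matrix of $H_0+V$ across block $(j,i)$, we obtain
$$\sum_{i=0}^{k_j}\|T^{(j,i)}(E)\|\ge j(k_j+1)\qquad\text{for all }E\in I_j.\tag{19}$$

Let $S=\{\mathfrak m_{H_0+V}=1\}$. Apply Theorem 2 to $H_0+V$ with $h=0$ and $p=2$. By Cauchy–Schwarz, $\int_S\|T^V_{n,m}\|\,w\,dE\le C$ for all $n,m$. Integrating (19) gives
$$\int_{S\cap I_j}w\,dE\le C/j.$$
The intervals $I_j$ increase to $(-2,2)$, so $|S\cap(-2,2)|=0$. Since $B_n+V_n\to0$, the essential spectrum is $[-2,2]$. Hence $H_0+V$ has no a.c. spectrum. ∎

Multiplying this $V$ by independent symmetric random signs restores all of the a.c. spectrum almost surely, by Theorem 1.
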